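\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fM}{\mathfrak M}
\newcommand{\sT}{\mathsf T}
\newcommand{\cH}{\mathcal H}

\title{Entire modulations of periodic reaction diffusion waves: Exactness of the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all solutions of a reaction diffusion system on the line that remain, for all positive and negative times, uniformly locally close to a diffusively stable periodic wave whose dispersion relation has nonzero curvature. Up to integer shifts of phase, they correspond one-to-one to the positive measures on an interval of wave numbers, and translations in space and time act linearly on the measures. These solutions attract every nearby solution, with no localization imposed on perturbation, phase or wave number. On them, the system is exactly conjugate to its Whitham equation.
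\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine the whole local attractor of a spectrally stable periodic wave of a reaction diffusion system. The attractor is infinite-dimensional. It contains the neighboring waves, the weak shocks between them, and solutions in which any number of shocks, or a continuum of them, merge. We show that it obeys an exact nonlinear superposition principle, and that the Whitham equation describes the dynamics on it exactly, up to a change of variables.

Working in the frame of the wave, and scaling its wave number to one, we consider
\begin{equation}\label{rd}
u_t=Du_{xx}+c_*u_x+f(u),\qquad x\in\R,\quad u\in\R^n,
\end{equation}
under the following assumptions.
\begin{enumerate}
\item[(H1)] $f$ is smooth and $D+D^T$ is positive definite.
\item[(H2)] Equation \eqref{rd} has a stationary solution $\bar u$ of minimal period one.
\end{enumerate}
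Let $L=D\pa_x^2+c_*\pa_x+df(\bar u)$, and let $L_\xi=e^{-i\xi x}Le^{i\xi x}$ act on $1$-periodic functions. We impose the usual conditions of \emph{diffusive spectral stability} \cite{S,JNRZ2}.
\begin{enumerate}
\item[(D1)] The spectrum of $L$ on $L^2(\R)$ lies in $\{\Re\lambda<0\}\cup\{0\}$.
\item[(D2)] For some $c>0$, the spectrum of $L_\xi$ lies in $\{\Re\lambda\le-c\xi^2\}$ for $|\xi|\le\pi$.
\item[(D3)] Zero is an algebraically simple eigenvalue of $L_0$.
\end{enumerate}
By (D3), $\bar u$ belongs to a smooth family of \emph{wave trains} $U(kx+\omega(k)t;k)$, with $U$ $1$-periodic in its first argument, $U(\cdot;1)=\bar u$ and $\omega(1)=0$. The linearization about each of them has solutions $e^{i\xi x+\lambda t}\phi(kx+\omega(k)t)$, with $\phi$ periodic and
\begin{equation}\label{disp}
\lambda=i\omega'(k)\xi-d(k)\xi^2+O(\xi^3),\qquad d(k)>0 .
\end{equation}
Slow modulations of the phase are formally governed \cite{HK,DSSS,JNRZ2} by the Whitham equation
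\begin{equation}\label{wh}
\Psi_t=\omega(\Psi_x)+d(\Psi_x)\Psi_{xx}.
\end{equation}
Our last assumption is that this equation is genuinely nonlinear.
\begin{enumerate}
\item[(H3)] $\omega''(1)\neq0$.
\end{enumerate}
The reflection $x\mapsto-x$ reverses the sign of $\omega''$, so we take $\omega''(1)>0$.

\medskip
Let us recall what is known. Stability under localized perturbations was proved in \cite{S,JZ}. Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ1,JNRZ2}, and Sandstede, Scheel, Schneider and Uecker \cite{SSSU}, allowed small phase offsets and showed that \eqref{wh} gives the leading-order behavior. Large offsets were treated in \cite{IS}, bounded perturbations in \cite{dR}, and bounded phase modulations in \cite{AdR}. In all these results the phase modulation is bounded, and the solution relaxes locally to translates of $\bar u$.

Much more can happen when the wave number is allowed to vary without decay. For general systems, \cite{DSSS} justifies modulation equations on long finite time intervals. It also constructs weak shocks, or \emph{sinks}, which are stable under exponentially localized perturbations \cite{DSSS,SS}. The behavior near shock-type solutions is posed as an open problem in \cite[\S1.1]{JNRZ2}, and stability under wave number offsets is recorded as open in \cite{AdR}. See \cite{BK,GM} for offsets in the real Ginzburg--Landau equation.

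\medskip
We measure the distance to the wave by
\[
[u]:=\sup_{x\in\R}\ \inf_{\theta\in\R}\ \|u(x+\cdot)-\bar u(\theta+\cdot)\|_{L^\infty(-1,1)} .
\]
Thus $[\bar u(\psi_0)+v_0]\lesssim\|\psi_0'-1\|_{L^\infty}+\|v_0\|_{L^\infty}$, where $A\lesssim B$ means $A\le CB$ for a constant $C$. A solution is \emph{entire} if it is defined for all $t\in\R$.

Let $\fM_\eps$ be the set of finite, nonzero, positive Borel measures on $[1-\eps,1+\eps]$, with the weak topology. Put
\begin{equation}\label{tilt}
\beta(k):=\frac{\omega''(k)}{2d(k)}>0,\qquad
\sT_{x,t,\theta}\,\mu:=e^{\beta(k)(kx+\omega(k)t-\theta)}\mu ,
\end{equation}
and let $\Psi_\mu(x,t)$ be the unique $\theta$ for which $\sT_{x,t,\theta}\mu$ has mass one. For Burgers' equation, where $\beta$ is constant, $\Psi_\mu=\beta^{-1}\log\int e^{\beta(kx+\omega t)}d\mu$ is the Hopf--Cole superposition of plane waves. Hypotheses (H1)--(H3) and (D1)--(D3) are assumed throughout. We can now state the main theorem.

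\begin{theorem}[Classification]\label{main}
There are $\eps_*>0$, $C_*\ge1$ and a map $\mu\mapsto u_\mu$ from $\fM_{\eps_*}$ to entire solutions of \eqref{rd} with the following properties.
\begin{enumerate}
\item[(i)] If $\mu\in\fM_\eps$ and $\eps\le\eps_*$, then
\[
\sup_{t\in\R}\,[u_\mu(t)]\le C_*\eps,\qquad \sup_{\R^2}|u_\mu-\bar u(\Psi_\mu)|\le C_*\eps^{1/4}.
\]
\item[(ii)] Every entire solution with $\sup_t[u(t)]\le\eps\le\eps_*/C_*$ equals $u_\mu$ for some $\mu\in\fM_{C_*\eps}$.
\item[(iii)] $u_\mu=u_{\mu'}$ if and only if $\mu'=e^{j\beta}\mu$ for some $j\in\Z$. The induced map is a homeomorphism of the compact space $\fM_{\eps_*}/\Z$ onto its image in $C_{\rm loc}(\R^2)$.
\item[(iv)] $u_\mu(\cdot+x,\cdot+t)=u_{\sT_{x,t,0}\mu}$ for all $(x,t)\in\R^2$.
\end{enumerate}
\end{theorem}

These solutions capture the large-time behavior of all nearby data.

\begin{theorem}[Attraction]\label{attr}
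Let $u_0$ be bounded and uniformly continuous, with $\eps:=[u_0]$ small enough. Then the solution of \eqref{rd} is global, $[u(t)]\le C\eps$ for $t\ge0$, and for every $r>0$
\[
\lim_{t\to\infty}\ \sup_{x\in\R}\ \inf_{\mu\in\fM_{C\eps}}\|u(x+\cdot,t+\cdot)-u_\mu\|_{L^\infty([-r,r]^2)}=0 .
\]
If moreover $u_0(x)-U(k_\pm x+\theta_\pm;k_\pm)\to0$ as $x\to\pm\infty$, with $k_-<k_+$, then $\|u(t)-u_\mu(t)\|_{L^\infty(\R)}\to0$ for a measure $\mu$ with support $\{k_-,k_+\}$.
\end{theorem}

The same measures classify the entire solutions of \eqref{wh}, which gives the exactness announced in the title. Let $\mathcal W_\eps$ be the set of entire solutions of \eqref{wh} with $|\Psi_x-1|\le\eps$, with the topology of locally uniform convergence.

\begin{corollary}[Conjugacy]\label{conj}
For small $\eps$ there is a homeomorphism $\Psi\mapsto u^\Psi$ of $\mathcal W_\eps/\Z$ onto $\{u_\mu:\mu\in\fM_\eps\}$ that commutes with all translations in space and time. It satisfies $\sup_{\R^2}|u^\Psi-\bar u(\Psi)|\lesssim\eps^{1/4}$.
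\end{corollary}

One can also read off all coherent structures near the wave.

\begin{corollary}[Defects]\label{defects}
Let $\mu\in\fM_{\eps_*}$.
\begin{enumerate}
\item[(i)] If $\mu=e^{\beta(k)\theta}\delta_k$, then $u_\mu=U(kx+\omega(k)t+\theta;k)$.
\item[(ii)] If $\mu$ has support $\{k_-,k_+\}$, $k_-<k_+$, then $u_\mu$ is a sink. It approaches wave trains with wave numbers $k_\pm$ as $x\to\pm\infty$, and is stationary or time-periodic in the frame of speed $-(\omega(k_+)-\omega(k_-))/(k_+-k_-)$.
\item[(iii)] In no other case is $u_\mu$ invariant under a nonzero translation of $(x,t)$.
\item[(iv)] If $\mu$ has finite support, then, locally about each $x$ and uniformly in $x$, $u_\mu$ approaches sinks joining consecutive atoms as $t\to-\infty$, and the sink joining the extreme atoms as $t\to+\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
By Corollary \ref{defects}(iii), there are no sources, contact defects or transmission defects near the wave, whatever their speed and temporal period. The last assertion of Theorem \ref{attr} settles the problem of \cite[\S1.1]{JNRZ2} for weak shocks. It needs no rate of convergence at infinity and no smallness of the phase difference between the data and the sink.
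\end{remark}

\begin{remark}
Multiplication of $\mu$ by any positive continuous function of $k$ commutes with \eqref{tilt}. The attractor therefore carries an infinite-dimensional commutative group of symmetries, although \eqref{rd} has in general only the translations. In particular, the phase shift $\mu\mapsto e^{\theta\beta}\mu$ is an exact symmetry of the attractor for every real $\theta$.
\end{remark}

\subsection{Discussion and open problems}

The closest precedent for Theorem \ref{main} concerns Burgers' equation. Its bounded entire solutions are represented by measures through the Hopf--Cole transform and Widder's theory of positive caloric functions \cite{Wi}; see Gallay and Scheel \cite{GS}. Merging viscous shocks for other conservation laws are constructed in \cite{Se,GS}, and measures parametrize a family of entire solutions of the Fisher--KPP equation in \cite{HN}. We know of no earlier classification even for \eqref{wh} with general $\omega$ and $d$. For \eqref{rd} there is no linearizing transform and no maximum principle, and there is no spectral gap on which to base a center manifold.

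The proof has three steps. First, we construct a phase $\psi$, a local function of $u$, that solves \eqref{wh} up to a second derivative and a term quadratic in the distance to the wave trains. Second, we attach to each point $(x_0,t_0)$ an explicit weight $m$, which is a Hopf--Cole transform of $\psi$ with an exponent that varies from one backward characteristic to another. Its mass is conserved up to cubic errors. Dissipation of Fisher information makes the errors integrable over infinite time, and $\mu$ is the limit of $m\,dx$ as $t\to-\infty$. Third, $m$ is also an approximate solution of the adjoint linearized equation. This yields a comparison estimate for two solutions, with errors proportional to their distance, and hence both stability and exact uniqueness.

Several ingredients are borrowed. The Bloch estimates follow \cite{JZ,JNRZ2}, and are used in the manner of the large-scale regularity theory of Avellaneda and Lin \cite{AL}. Testing against an adjoint solution is Evans's method \cite{E}. Dissipation of Fisher information goes back to McKean \cite{McK}, and the change of variables in Lemma \ref{uniq} is Appell's \cite{Wi}. Hopf--Cole transforms with a constant exponent are used for wave trains in \cite{dR,AdR}.

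Our results are local in the wave number and say nothing about strong shocks. Hypothesis (H3) excludes symmetric stationary patterns, for which we expect wave trains to be the only nearby entire solutions. We obtain no rate in Theorem \ref{attr}, and the exponent $1/4$ is not meant to be sharp.

\section{Preliminaries}

An \emph{$\eps$-solution} on a time interval $J$ is a solution with $[u(t)]\le\eps$ for $t\in J$. Phases fitted on overlapping windows differ by $O(\eps)$ modulo one. Together with parabolic regularity, this gives for each $x$ and each $t\ge\inf J+1$ a phase $\theta$ such that
\begin{equation}\label{tube}
|\pa_z^j(u(x+z,t')-\bar u(\theta+z))|\le C_{j,T}\,\eps\,(1+|z|),\qquad t'\in[t,t+T]\cap J,\quad j\ge0 .
\end{equation}

Put $P_{\theta,k}(z):=U(\theta+kz;k)$. A \emph{local functional} is a smooth function $G$, defined near the circle $\{P_{\theta,1}\}$ in some space $C^N[-\ell,\ell]$, whose differential at $P_{\theta,k}$ has the form
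\[
W\mapsto\int K(z;\theta,k)\cdot W(z)\,dz ,
\]
with a smooth kernel $K$ compactly supported in $z$. Along a solution we write $G(x,t)=G(u(x+\cdot,t))$. Then $\pa_xG$ is a local functional, with kernel $(k\pa_\theta-\pa_z)K$. So are $\pa_tG$, computed from \eqref{rd}, and the spatial average $\Pi*G$, where $\Pi=\mathbf 1_{[-1/2,1/2]}$.

We use three classes of local functionals:
\begin{itemize}
\item $\fF$: those whose value at $P_{\theta,k}$ depends only on $k$;
\item $\fF_1$: those that vanish at every $P_{\theta,k}$;
\item $\fF_2$: those that vanish there together with their differential.
\end{itemize}
The derivatives $\pa_x$ and $\pa_t$ map $\fF$ to $\fF_1$ and $\fF_2$ to itself, and $\fF_1\cdot\fF_1\subset\fF_2$. We write $\equiv$ for equality modulo $\fF_2$.

Let $L^k=k^2D\pa_y^2+(c_*k-\omega(k))\pa_y+df(U(y;k))$ act on $1$-periodic functions. Its kernel is spanned by $U'=\pa_yU$. Let $U^{ad}$ be the adjoint null vector with $\int_0^1U^{ad}\cdot U'=1$. Take $\chi=\Pi*\Pi*\chi_0$, with $\chi_0\in C_c^\infty$ even and of integral one. For $1$-periodic $g$,
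\begin{equation}\label{chi}
\int\chi g=\int_0^1g,\qquad\int\chi'g=0,\qquad\int y\chi'(y)g(y)\,dy=-\int_0^1g .
\end{equation}
We define local functionals $(\Theta,\mathsf k)(u)\in\R/\Z\times\R$ as the solution $(\theta,k)$ of
\[
\int\chi^{(j)}(kz)\,U^{ad}(\theta+kz;k)\cdot(u-P_{\theta,k})(z)\,dz=0,\qquad j=0,1 .
\]
By \eqref{chi}, the Jacobian at $u=P_{\theta,k}$ is triangular and invertible, so the implicit function theorem applies. Again by \eqref{chi}, the differential of $\mathsf k$ at $P_{\theta,k}$ vanishes on $V_{\theta,k}:=V(\theta+k\,\cdot)$ for every $1$-periodic $V$.

\begin{lemma}\label{coh}
For every $G\in\fF_1$ there are $G_0\in\fF_1$ and $G_1\in\fF$ with $G\equiv\pa_tG_0+\pa_xG_1$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of $G$, and set $a(y;k)=\int K(z;y-kz,k)\,dz$. Then
\[
\int_0^1dG(P_{\theta,k})[V_{\theta,k}]\,d\theta=\int_0^1a\cdot V\qquad\text{for $1$-periodic }V .
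\]
Taking $V=U'$ gives zero. We may therefore solve $(L^k)^*b=a$ with $\int_0^1b\cdot U'=0$, smoothly in $k$. Define $G_0\in\fF_1$ by
\[
G_0(u)=\int k\chi(kz)\,b(\theta+kz;k)\cdot(u-P_{\theta,k})\,dz,\qquad(\theta,k)=(\Theta,\mathsf k)(u).
\]
Then $dG_0(P_{\theta,k})[V_{\theta,k}]=\int_0^1b\cdot V$ for every $\theta$. Differentiating along the linearized flow $V_t=L^kV$, we find $d(\pa_tG_0)(P_{\theta,k})[V_{\theta,k}]=\int_0^1b\cdot L^kV=\int_0^1a\cdot V$. After replacing $G$ by $G-\pa_tG_0$, we may thus assume that $a=0$.

In that case
\[
K_1(z;\theta,k):=\int_z^\infty K(z';\theta+kz-kz',k)\,dz'
\]
is compactly supported in $z$, and $(k\pa_\theta-\pa_z)K_1=K$. Put $j_0=\int K_1\cdot\pa_\theta P\,dz$ and $j_1=\int K_1\cdot\pa_kP\,dz$. The kernel $K$ annihilates $\pa_\theta P$ and $\pa_kP$, and $(k\pa_\theta-\pa_z)P=0$. Hence $\pa_\theta j_0=0$ and $k\pa_\theta j_1=-j_0$. Periodicity in $\theta$ forces $j_0=0$ and $j_1=j_1(k)$. Consequently
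\[
G_1(u):=\int K_1(z;\theta,k)\cdot(u-P_{\theta,k})\,dz+\int_1^kj_1,\qquad(\theta,k)=(\Theta,\mathsf k)(u),
\]
belongs to $\fF$ and has kernel $K_1$. So $G-\pa_xG_1\in\fF_2$.
\end{proof}

\begin{proposition}\label{phase}
There are an $\R/\Z$-valued local functional $\psi$, equal to $\theta$ at $P_{\theta,k}$, and functionals $R_1\in\fF$, $R_2\in\fF_2$, such that
\begin{equation}\label{pe}
\psi_t=\omega(\psi_x)+d(\psi_x)\psi_{xx}+\pa_x^2R_1+R_2 .
\end{equation}
Moreover, $\psi$ and $R_1$ are the averages by $\Pi$ of functionals of the same respective kinds.
\end{proposition}

\begin{proof}
By Lemma \ref{coh}, $\Theta_t-\omega(\Theta_x)\equiv\pa_tG_0+\pa_xG_1$. For $\psi^1=\Theta-G_0$ this gives
\[
\psi^1_t\equiv\omega(\psi^1_x)+\pa_xH,\qquad H=G_1+\omega'(\psi^1_x)G_0\in\fF .
\]
Let $g(k)$ be the value of $H$ at $P_{\theta,k}$. Apply the lemma again, to get $H-g(\psi^1_x)\equiv\pa_tH_0+\pa_xH_1$. For $\psi^2=\psi^1-\pa_xH_0$ we obtain
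\[
\psi^2_t\equiv\omega(\psi^2_x)+\pa_xg(\psi^2_x)+\pa_x^2\big(H_1+\omega'(\psi^2_x)H_0+g'(\psi^2_x)\pa_xH_0\big).
\]
Set $\psi=\Pi*\psi^2$, using a local lift. For smooth $F$ we have $\Pi*F(\psi^2_x)\equiv F(\psi_x)$. Averaging therefore gives \eqref{pe}, with $g'$ in place of $d$.

To identify $g'$, linearize this identity along the solution associated with \eqref{disp}. The variations of $\psi$ and $R_1$ are $e^{i\xi x+\lambda t}$ times periodic functions of $kx+\omega(k)t$, and at $\xi=0$ these functions are $1$ and $0$ respectively. Averaging over a period yields $\lambda-i\omega'\xi+g'\xi^2=O(\xi^3)$. Thus $g'=d$.
\end{proof}

Along an $\eps$-solution we lift $\psi$ to a real-valued function, unique up to an integer. For $t\ge\inf J+1$, the quantities $\psi_x-1$, $\psi_t$ and $\psi_{xx}$ are $O(\eps)$.

\section{Linear estimates}

Let $S(t)=e^{tL}$ and $\nabla W=W(\cdot+1)-W$. Let $\lambda(\xi)$, $\phi(\xi)$ be the critical eigenvalue and eigenfunction of $L_\xi$, analytic near $\xi=0$, with $\phi(-\xi)=\overline{\phi(\xi)}$ for real $\xi$. Expand
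\[
e^{i\xi x}\phi(\xi,x)=\Phi_0+i\xi\Phi_1+(i\xi)^2\Phi_2+\cdots,\qquad\Phi_0=\bar u' .
\]
Then $\nabla\Phi_1=\Phi_0$ and $\nabla\Phi_2=\Phi_1+\frac12\Phi_0$. The function $\Phi_1-\pa_kP_{0,1}$ is periodic, and $L$ maps it to a multiple of $\bar u'$. By (D3) it is itself such a multiple (compare \cite[Lemma 2.1]{JNRZ2}). So $\Phi_0$ and $\Phi_1$ span the tangent space to the wave trains.

Fix $N\ge1$ and $\ell\ge4$ so large that $\psi,R_1,R_2$, and their derivatives of order at most three, are defined on $C^N[1-\ell,\ell-1]$. Write $|W|_x=\|W\|_{C^N[x-\ell,x+\ell]}$.

\begin{lemma}\label{lin}
For $q\in\{0,1,2\}$, $x\in[0,1]$, large $T$ and bounded $W$,
\[
\inf_{b_0,\dots,b_q}\Big|S(T)W-\sum_{i\le q}b_i\Phi_i\Big|_x\lesssim T^{-3/4}\Big(\|e^{-2|\cdot|/T}\nabla^qW\|_{L^2(\R)}+\|W\|_{L^2(-2,2)}\Big).
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound $AS(T)W$, where $A$ is a linear form of norm one for $|\cdot|_x$ that annihilates $\Phi_0,\dots,\Phi_q$. Split $W=W^++W^-$, with supports in $\R^\pm$. On the segment $|\Re\xi|\le\pi$, $\Im\xi=-2/T$, set $W_\xi=\sum_je^{-ij\xi}W^+(\cdot+j)$. Then $W^+=\frac1{2\pi}\int W_\xi\,d\xi$, and $e^{-i\xi\cdot}W_\xi$ is periodic.

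By (D1)--(D3) and analytic perturbation theory, $e^{TL_\xi}$ is $O(e^{-cT})$ as a map from $L^2$ to $C^N$, apart from its critical part near $\xi=0$. For that part we use $\Re\lambda(\xi)\le-c(\Re\xi)^2+C/T$ and $A(e^{i\xi\cdot}\phi(\xi))=O(|\xi|^{q+1})$. Hence
\[
|AS(T)W_\xi|\lesssim\big(|\xi|^{q+1}e^{-cT(\Re\xi)^2}+e^{-cT}\big)\|W_\xi\|_{L^2(0,1)} .
\]
Now $\nabla^qW_\xi=(e^{i\xi}-1)^qW_\xi$, and $|e^{i\xi}-1|\gtrsim|\xi|\ge2/T$. The function $|\xi|e^{-cT(\Re\xi)^2}+T^qe^{-cT}$ has norm $O(T^{-3/4})$ in $L^2$ of the segment. By the Cauchy--Schwarz inequality and Parseval's identity,
\[
|AS(T)W^+|\lesssim T^{-3/4}\|e^{-2|\cdot|/T}\nabla^qW^+\|_{L^2}.
\]
Finally, $\nabla^qW^+$ differs from $\mathbf 1_{\R^+}\nabla^qW$ only by values of $W$ on $(0,2)$. For $W^-$, use $\Im\xi=2/T$.
\end{proof}

We transfer this estimate to solutions of \eqref{rd}. Let $u,\tilde u$ be $\eps$-solutions on $J$ with
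\[
B:=\sup_{t\in J}\|\tilde u(t)-u(t)\|_{L^\infty}\le\eps .
\]
Let $w=\tilde\psi-\psi$ be the difference of their phases, lifted so as to be small, and write $\delta G$ for $G(\tilde u)-G(u)$. Define the distances
\[
E_0=|\tilde u-u|_x,\qquad E_1=\inf_{|a|\le1/4}|\tilde u-u(\cdot+a)|_x,\qquad E_2=\inf_{\theta,k}|u-P_{\theta,k}|_x ,
\]
where $k$ ranges over a fixed neighborhood of $1$, and their delayed averages
\[
\rho_q(x,t)=T^{-3/4}\Big(\sum_{j\in\Z}e^{-2|j|/T}E_q(x+j,t-T)^2\Big)^{1/2}.
\]
For $t\ge\inf J+1$ we have $E_2\lesssim\eps$. Also $|w|$, $E_0$, $E_1$ and the optimal shift $a$ are $O(B)$. Taylor's formula, applied first between $\tilde u$ and $u(\cdot+a)$ and then along translates of $u$, gives
\begin{equation}\label{tay}
\begin{aligned}
&|G|\lesssim E_2\quad(G\in\fF_1),&&|\delta G|\lesssim E_1+BE_2\quad(G\in\fF),\\
&|R_2|\lesssim E_2^2,&&|\delta R_2|\lesssim(E_1+E_2)E_1+BE_2^2,
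\end{aligned}
\end{equation}
for the finitely many functionals that we use.

\begin{proposition}\label{smooth}
Let $T$ be large, $\eps\le\eps(T)$ and $t\ge\inf J+T+1$. Then, with implicit constants independent of $T$,
\begin{align}
|\tilde u-u|&\lesssim|w|+T^{-1/4}B,&|w_x|+|w_t|&\lesssim T^{-1/4}B,\label{s0}\\
E_1&\lesssim|w_x|+\rho_1+C_TBE_2,&|\pa_x\delta R_1|&\lesssim\rho_1+C_TBE_2,\label{s1}\\
E_2&\lesssim|\psi_{xx}|+\rho_2,&|\pa_x^2R_1|&\lesssim\rho_2.\label{s2}
\end{align}
\end{proposition}

\begin{proof}
We treat $q=0,1,2$ together, taking $\tilde u=u$ when $q=2$. The \emph{comparison solutions} are $u$ itself if $q=0$, its translates if $q=1$, and the wave trains if $q=2$. After a translation, $x\in[0,1]$ and \eqref{tube} holds on $[t-T,t]$ with $\theta=x$.

Let $u^j$ be a comparison solution realizing $E_q(x+j,t-T)$, and put $W=(\tilde u-u^0)(t-T)$. The local parameters of $u^j$ and $u^{j+1}$ differ by at most a constant times the sum of the two distances. Hence those of $u^j$ and $u^0$ differ at $x+j$ by $O(\Sigma_j)$, where
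\[
\Sigma_j=(1+|j|)\sum_{|i|\le|j|}E_q(x+i,t-T).
\]
For $q=1,2$, the operator $\nabla^q$ applied to a comparison solution depends on these parameters with Lipschitz constant $O(\eps)$. Indeed $\nabla u_x=O(\eps)$, and $\nabla^2P_{\theta,k}$ is $(k-1)^2$ times a smooth function. Thus, on $[x+j-2,x+j+2]$,
\[
|W|\lesssim\Sigma_j,\qquad|\nabla^qW|\lesssim E_q(x+j,t-T)+\eps\Sigma_j .
\]
For $\eps\le\eps(T)$, the right side in Lemma \ref{lin} is therefore $O(\rho_q)$, and $\|e^{-|\cdot|}W\|_{L^2}\le C_T\rho_q$.

The difference $\tilde u-u^0$ solves the linearized equation about $\bar u$ with a perturbed zeroth-order coefficient. By \eqref{tube}, the perturbation and its derivatives are bounded by $C_T\eps(1+|\cdot|)$. Duhamel's formula and parabolic smoothing in exponentially weighted spaces give
\[
|(\tilde u-u^0)(t)-S(T)W|_x\le C_T\eps\rho_q .
\]
The optimal coefficients $b_i$ in Lemma \ref{lin} are bounded by $C_T\rho_q$. Those with $i<q$ are absorbed by changing the parameters of $u^0$, with error at most $C_T\eps\rho_q$. We obtain a comparison solution $u^\flat$ and a number $b$ with
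\[
|\tilde u(t)-u^\flat(t)-b\Phi_q|_x\lesssim\rho_q,\qquad|b|\le C_T\rho_q .
\]
For each of our functionals it follows that $G(\tilde u)-G(u^\flat)=b\,dG[\Phi_q]+O(\rho_q)$, the differential being taken at $\bar u$.

We claim that
\[
\pa_x^qd\psi[\Phi_q]=1,\qquad\pa_x^qdR_1[\Phi_q]=0 .
\]
For $q\le1$ this holds because $\Phi_q$ is tangent to the wave trains. For $q=2$, note that $\pa_x\Pi*$ is a translate of $\nabla$, and that $\nabla\Phi_2=\Phi_1+\frac12\Phi_0$. The claim then follows from the last sentence of Proposition \ref{phase}.

Consequently $b=\pa_x^q\big(\psi(\tilde u)-\psi(u^\flat)\big)+O(\rho_q)$, while $E_q\lesssim|b|+\rho_q$. For $q=2$ this gives \eqref{s2}. For $q=1$ it gives \eqref{s1}, since $u^\flat=u(\cdot+a)$ with $|a|\le C_TB$, and such a translation changes $\psi_x$ and $\pa_xR_1$ by at most $C_TBE_2$. For $q=0$ it gives \eqref{s0}, since $\rho_0\lesssim T^{-1/4}B$ and the differentials of $\psi_x$ and $\psi_t$ annihilate $\Phi_0$.
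\end{proof}

If a positive weight $m$ satisfies $|\pa_x\log m|+|\pa_t\log m|\le1/T$, then $m(x,t)\le e^{1+|j|/T}m(x+j,t-T)$. Therefore
\begin{equation}\label{delay}
\Big(\int m\rho_q^2\,dx\Big)(t)\lesssim T^{-1/2}\Big(\int mE_q^2\,dx\Big)(t-T).
\end{equation}

\section{Nonlinear stability estimates}

Constants are chosen in the following order: $T$ large, $\kappa_0$ small, $s_*\ge T$ large, and $\eps$ small.

\subsection{A Hopf--Cole weight}

Choose a smooth nondecreasing function $\mathsf K:\R\to[1-2\kappa_0,1+2\kappa_0]$ with $\mathsf K'\lesssim1$. We require that it inverts $\omega'$ on $\omega'([1-\kappa_0,1+\kappa_0])$, and is locally constant outside $\omega'([1-2\kappa_0,1+2\kappa_0])$. Let $\mathsf L$ be its primitive with $\mathsf L(v_*)=v_*$, where $v_*=\omega'(1)$. Near $v_*$, the function $\mathsf L$ is the Legendre transform of $\omega$.

Given an $\eps$-solution, a base point $(x_0,t_0)$ and a base phase $\theta_0$, we set, for $s:=t_0-t\ge s_*$,
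\begin{equation}\label{m}
v=\frac{x-x_0}s,\qquad\kappa=\mathsf K(v),\qquad h=\psi-\theta_0-s\mathsf L(v),\qquad
m=\frac{e^{\beta(\kappa)h}}{\sqrt{4\pi d(\kappa)s}} .
\end{equation}
Unless otherwise stated, $\theta_0=\psi(x_0,t_0)$. We also write
\[
k=\psi_x,\qquad p=h_x=k-\kappa,\qquad\nu=\frac{\log^2s}s,\qquad\gamma^2=p^2+E_2+\nu,
\]
\[
M(t)=\int m\,dx,\qquad Q(t)=\int m\gamma^4\,dx,\qquad\cH=\pa_t-\omega'(k)\pa_x-\pa_x\,d(k)\,\pa_x .
\]

Suppose that $|\theta_0-\psi(x_0,t_0)|\le1$. Then $|h_x|+|h_t|\lesssim\kappa_0$. Where $\mathsf K'\ne0$, we also have $|h|\lesssim\kappa_0s$ and $|\kappa_x|+|\kappa_t|\lesssim1/s$. So
\[
|\pa_x\log m|+|\pa_t\log m|\lesssim\kappa_0+1/s,
\]
and \eqref{delay} applies. Moreover $m$ decays exponentially in $x$.

\begin{lemma}\label{ident}
Let $|\theta_0-\psi(x_0,t_0)|\le1$ and $M(t)\le2$, and put $\Omega=\{x:h\ge-\log^2s\}$. Then
\begin{equation}\label{off}
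\int_{\R\setminus\Omega}(s+|x-x_0|)^{10}m\,dx\le s^{-10},
\end{equation}
and on $\Omega$,
\begin{equation}\label{on}
|\kappa-1|+|p|\lesssim\eps+\sqrt\nu,\qquad m_x=m(\beta(\kappa)p+O(\nu)),\qquad|m_{xx}|\lesssim\gamma^2m .
\end{equation}
For smooth $F$ with bounded derivatives,
\begin{align}
\frac d{dt}\int mF&=\int m\,(F_t-vF_x+d(\kappa)F_{xx})+\mathrm{Err}_1,\label{fw}\\
\frac d{dt}\int mF&=\int m\,\cH F+\mathrm{Err}_2,\label{ad}
\end{align}
where $|\mathrm{Err}_i|\lesssim\int m(\gamma^3|F|+\gamma^2|F_x|)+s^{-10}\|F\|_{W^{1,\infty}}$.
\end{lemma}

\begin{proof}
Since $|m_x|\le m$, we have $m\lesssim M$, so $h\lesssim\log s$. Integrating $h_x=k-\kappa$, with $|k-1|\lesssim\eps$, we get
\[
h\le C\log s-cs\min(|v-v_*|^2,\kappa_0|v-v_*|)\qquad\text{for }|v-v_*|\ge C\eps .
\]
This gives \eqref{off} and the first bound in \eqref{on}.

On $\Omega$ we therefore have $|h|\le\log^2s$ and $v=\omega'(\kappa)$. With $\beta,d,\omega''$ evaluated at $\kappa$,
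\[
\kappa_x=\frac1{s\omega''},\qquad(\pa_t-v\pa_x)\kappa=0,\qquad\pa_t(s\mathsf L(v))=\omega(\kappa),\qquad\tfrac12\omega''=\beta d .
\]
Differentiating $\log m$ gives the formula for $m_x$, and
\[
m_{xx}=m(\beta p_x+\beta^2p^2+O(\gamma^3)),\qquad|p_x|\lesssim\gamma^2 .
\]
By \eqref{pe} and \eqref{tay},
\[
(\pa_t-v\pa_x)h=\beta d\,p^2+d\,(p_x+\kappa_x)+\pa_x^2R_1+O(\gamma^3).
\]
Now $(\pa_t-v\pa_x)\log m=\frac1{2s}+\beta(\pa_t-v\pa_x)h$, while $\beta d\kappa_x=\frac1{2s}$ and $v_x=\frac1s$. Hence
\begin{equation}\label{FP}
m_t-(vm)_x-(d(\kappa)m)_{xx}=m(\beta\pa_x^2R_1+O(\gamma^3)).
\end{equation}
Next, $\omega'(k)-v=2\beta dp+O(p^2)$, and the derivative of this function is $2\beta dp_x+O(\gamma^3)$. So
\[
((\omega'(k)-v)m)_x=2d\,m_{xx}+O(\gamma^3m).
\]
Both $(d(k)m_x)_x$ and $(d(\kappa)m)_{xx}$ equal $d\,m_{xx}+O(\gamma^3m)$. Thus \eqref{FP} also holds with left side $m_t-(\omega'(k)m)_x+(d(k)m_x)_x$.

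Multiply the two identities by $F$ and integrate. In the term containing $R_1$, integrate by parts once and use $|\pa_xR_1|\lesssim\gamma^2$. Outside $\Omega$, every term is at most $m$ times a polynomial in $s+|x-x_0|$, and \eqref{off} applies.
\end{proof}

From now on we use \eqref{on} under the integral sign without comment, at the price of errors $O(s^{-10})$. Note that $\gamma^2\lesssim\eps+\nu$ is small on $\Omega$.

\subsection{Almost conservation of mass}

\begin{proposition}\label{mass}
Let $u$ be an $\eps$-solution on $[t_1-T-1,t_0]$. Let $s_*\le s_0\le\eps^{-3/4}$, $t_2:=t_0-s_0\ge t_1$ and $\eta:=s_0^{-1/3}$. Then
\begin{equation}\label{m1}
\sup_{[t_1,t_2]}|M-1|+\int_{t_1}^{t_2}\!\!\int m\gamma^3\lesssim\eta .
\end{equation}
Moreover, for $A\ge s_0$ and $\sigma:=\min(s,A+t-t_1)$,
\begin{equation}\label{m2}
\int_{t_1}^{t_2}\sigma^{1/2}Q\,dt\lesssim\eta+A^{1/2}Z,\qquad
Z:=\Big(\int mp^2\Big)(t_1)+\int_{t_1-T}^{t_1}\!\int mE_2^2 ,
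\end{equation}
and $s_0^{1/2}Z\lesssim\eta$.
\end{proposition}

\begin{proof}
For the phase $\psi=x$, Laplace's method gives $M(t_2)=1+O(s_0^{-1/2})$. In general, $h$ differs from this case by $O(\eps(|x-x_0|+s_0))$. So
\[
M(t_2)=1+O(s_0^{-1/2}+\eps s_0)=1+O(\eta).
\]
By a continuity argument in $t_1$, it suffices to prove the estimates under the assumption $M\le2$ on $[t_1,t_2]$.

Let $I=\int mp^2$ and $r=\pa_x^2R_1+R_2$. We have $\cH k=r_x$, and $\cH\kappa=O(\gamma/s)$ on $\Omega$. Also $\cH(p^2)=2p\cH p-2d(k)p_x^2$. Apply \eqref{ad} with $F=p^2$, and move the derivative from $r_x$ onto $mp$. This yields
\[
I'+2\int m\,d(k)p_x^2\lesssim\int m(\gamma^2|r|+\gamma^2\nu+\gamma^5)+s^{-10}.
\]
The identity $\int(mp^3)_x=0$ reads
\[
\int m\big(\beta p^4+3p^2p_x+O(\nu|p|^3)\big)=O(s^{-10}),
\]
so $\int mp^4\lesssim\int mp_x^2+\nu^2$. Let $X=\int mE_2^2\le Q$. By \eqref{s2} and \eqref{delay},
\[
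Q\lesssim\int mp_x^2+\nu^2+T^{-1/2}X(t-T),\qquad\int mr^2\lesssim T^{-1/2}X(t-T)+\eps^2Q .
\]
Young's inequality and the smallness of $\gamma$ now give
\begin{equation}\label{fish}
I'+cQ\le CT^{-1/2}X(t-T)+C\nu^2,
\end{equation}
with $c,C>0$ independent of $T$. We take $T$ so large that $CT^{-1/2}\le c/4$.

Multiply \eqref{fish} by $\sigma^{1/2}$ and integrate over $[t_1,t_2]$. Since $\sigma(t+T)\le2\sigma(t)$, the delayed term is absorbed, up to $CA^{1/2}Z$. Since $|\sigma'|\le1$ and $I\le(2Q)^{1/2}$, the term containing $\sigma'$ is at most $\frac c4\sigma^{1/2}Q+C\sigma^{-3/2}$. Finally,
\[
\int_{t_1}^{t_2}(\sigma^{-3/2}+s^{1/2}\nu^2)\,dt\lesssim s_0^{-1/2}\log^4s_0\lesssim\eta .
\]
This proves \eqref{m2}.

By \eqref{on}, $Z\lesssim\eps^2+s_0^{-1}\log^2s_0$, so $s_0^{1/2}Z\lesssim\eta$. Taking $A=s_0$ in \eqref{m2} and using $\gamma^3\le\sigma^{1/2}\gamma^4+\sigma^{-3/2}$, we obtain $\iint m\gamma^3\lesssim\eta$. Then \eqref{ad} with $F=1$ gives $|M-1|\lesssim\eta$. This improves the assumed bound on $M$ and completes the proof.
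\end{proof}

\subsection{Comparison and stability}

\begin{proposition}\label{comp}
There are $T_1,\eps_1>0$ with the following property. Let $u,\tilde u$ be $\eps_1$-solutions on $J$ with $B\le\eps_1$. Let $t_1\ge\inf J+T+1$ and $t_1+T_1\le t_0\in J$. Let $m$ be the weight of $u$ based at $(x_0,t_0)$, and put $Y=\int mE_1^2$. Then
\[
|\tilde u-u|^2(x_0,t_0)+\int_{t_1}^{t_0-T_1}Y\,dt\le C\Big(\Big(\int mw^2\Big)(t_1)+\int_{t_1-T}^{t_1}Y\,dt\Big)+\frac14B^2 .
\]
\end{proposition}

\begin{proof}
Subtracting the two phase equations, we find
\[
\cH w=N_1+\pa_xN_2+\pa_x^2\delta R_1+\delta R_2,\qquad|N_1|+|N_2|\lesssim w_x^2 .
\]
Put $\Gamma=E_1+B\gamma^2$. By \eqref{tay},
\[
|w_x|+|\delta R_1|\lesssim\Gamma,\qquad|\delta R_2|\lesssim(\gamma^2+B)\Gamma,\qquad|w|+|w_x|\lesssim B .
\]
Apply \eqref{ad} with $F=w^2$. Integrate the term $\pa_xN_2$ by parts, and write
\[
\int mw\,\pa_x^2\delta R_1=-\int mw_x\,\pa_x\delta R_1+\int(m_xw)_x\,\delta R_1,\qquad
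|(m_xw)_x|\lesssim m(\gamma^2B+\gamma\Gamma).
\]
We obtain
\[
\frac d{dt}\int mw^2+2\int m\,d(k)w_x^2\lesssim\int m\big((B+\gamma)\Gamma^2+B\gamma^2\Gamma+|w_x||\pa_x\delta R_1|+B^2\gamma^3\big)+B^2s^{-10}.
\]
By \eqref{s1}, \eqref{delay} and Young's inequality,
\[
\frac d{dt}\int mw^2+cY(t)\le CT^{-1/2}Y(t-T)+C_TB^2\Big(\int m\gamma^3+s^{-10}\Big),
\]
again with $c,C>0$ independent of $T$. We fix $T$ once and for all, so that $CT^{-1/2}\le c/4$ both here and in \eqref{fish}. Integration and \eqref{m1} give
\[
\Big(\int mw^2\Big)(t_2)+\int_{t_1}^{t_2}Y\lesssim\Big(\int mw^2\Big)(t_1)+\int_{t_1-T}^{t_1}Y+\eta B^2 .
\]

It remains to pass to pointwise values. Apply \eqref{s0} with another delay $T'$, and take $T_1=s_0+T'$. Then
\[
|\tilde u-u|(x_0,t_0)\lesssim|w(x,t_2)|+T'^{-1/4}B\,(|x-x_0|+s_0)\qquad\text{for all }x .
\]
Square this and integrate against $m(\cdot,t_2)$, whose mass is at least $1/2$. The last term contributes $O(T'^{-1/2}s_0^2B^2)$. To conclude, choose $s_0$ large, then $T'$ large, then $\eps_1$ small.
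\end{proof}

\begin{proposition}\label{stab}
If $\eps=[u_0]$ is small enough, then the solution is global and $[u(t)]\le C\eps$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Let $\tilde u=u(\cdot+1,\cdot)$. On any fixed bounded time interval, $[u(t)]$ and $\|\tilde u(t)-u(t)\|_{L^\infty}$ are $O(\eps)$. Suppose that $[u(t)]\le\eps_1/2$ on $J=[0,t_*]$, so that $B\le\eps_1$. Proposition \ref{comp}, with $t_1=T+1$, gives $B^2\le C\eps^2+B^2/4$. Hence $B\lesssim\eps$.

Since $\psi=\Pi*\psi^2$, the difference $\psi_x-1$ is the value of $\delta\psi^2$ at $x-\frac12$. Thus $|\psi_x-1|+|\psi_{xx}|\lesssim\eps$ for $t\ge1$. By \eqref{s2},
\[
\sup_xE_2(t)\le C\eps+CT^{-1/4}\sup_xE_2(t-T).
\]
We may assume that $T$ was chosen with $CT^{-1/4}\le1/2$, and then $E_2\lesssim\eps$. It follows that
\[
[u(t)]\lesssim\sup_x(E_2+|\psi_x-1|)\lesssim\eps,
\]
with a constant independent of $t_*$. For small $\eps$, continuation in $t_*$ finishes the proof.
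\end{proof}

\section{Entire solutions and the Whitham equation}

Let $\mu_t$ be the image of the measure $m(x,t)\,dx$ under $x\mapsto\kappa$. For $\varphi\in C^2$, identity \eqref{fw} with $F=\varphi(\kappa)$ gives
\[
\Big|\frac d{dt}\int\varphi\,d\mu_t\Big|\lesssim\|\varphi\|_{C^2}(Q^{3/4}+s^{-2}).
\]
Suppose that the right side of \eqref{m2} is $O(1)$. H\"older's inequality then yields
\begin{equation}\label{rate}
\Big|\int\varphi\,d(\mu_t-\mu_{t'})\Big|\lesssim\|\varphi\|_{C^2}\big((t_0-t)^{-1/8}+A^{-1/8}\big),\qquad t_1\le t'\le t\le t_2 .
\end{equation}
For an entire $\eps$-solution, take $A=s_0$ in \eqref{m2} and let $t_1\to-\infty$. This gives
\begin{equation}\label{anc}
\int_{-\infty}^{t_2}s^{1/2}Q\,dt\lesssim1 ,
\end{equation}
so that \eqref{rate} holds with $A=\infty$.

\begin{lemma}\label{meas}
To each entire $\eps$-solution with lifted phase $\psi$ there corresponds $\mu=\mu[\psi]\in\fM_{C\eps}$ such that, for every base point and base phase,
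\begin{equation}\label{lim}
\mu_t\longrightarrow\sT_{x_0,t_0,\theta_0}\mu\qquad\text{as }t\to-\infty .
\end{equation}
Moreover $|\psi-\Psi_\mu|\lesssim\eps^{1/4}$ on $\R^2$, and $\mu[\psi]$ is continuous with respect to locally uniform convergence of $\psi$.
\end{lemma}

\begin{proof}
For $\theta_0=\psi(x_0,t_0)$, the limit exists by \eqref{rate}. It is supported in $|k-1|\lesssim\eps$ by \eqref{off} and \eqref{on}. Its mass is $1+O(\eps^{1/4})$, by \eqref{m1} with $s_0=\eps^{-3/4}$. Changing $\theta_0$ multiplies $m$ by an exponential of $\beta(\kappa)$, so the limit exists for all $\theta_0$. Define $\mu$ as the limit for $(x_0,t_0,\theta_0)=0$.

Now compare the weights based at $(x_0,t_0)$ and at the origin. Outside the union of their sets $\Omega$, both are negligible. On this union, the two functions $\kappa$ differ by $O(1/s)$, the two functions $s\mathsf L(v)$ differ by $\kappa x_0+\omega(\kappa)t_0+O(1/s)$, and $|h|\lesssim\log^2s$. Here the constants may depend on the base point and phase. The ratio of the weights is therefore
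\[
e^{\beta(\kappa)(\kappa x_0+\omega(\kappa)t_0-\theta_0)}(1+O(\nu)),
\]
which proves \eqref{lim}.

In particular, $\sT_{x,t,\psi(x,t)}\mu$ has mass $1+O(\eps^{1/4})$ for all $(x,t)$. As $\beta$ is bounded below, $|\psi-\Psi_\mu|\lesssim\eps^{1/4}$. Finally, for fixed $t$, the measure $\mu_t$ is continuous in $\psi$ by dominated convergence. Continuity of $\mu[\psi]$ follows because \eqref{rate} is uniform.
\end{proof}

\begin{lemma}\label{uniq}
If $\eps$ is small and two entire $\eps$-solutions have lifted phases with $\mu[\psi]=\mu[\tilde\psi]$, then they coincide.
\end{lemma}

\begin{proof}
Lemma \ref{meas} gives $|w|\lesssim\eps^{1/4}$. Hence $B\lesssim\eps^{1/4}$, and Proposition \ref{comp} applies with $J=\R$. Fix $(x_0,t_0)$. Letting $t_1\to-\infty$ in that proposition shows that $Y$ is integrable at $-\infty$, so $\int_{t_1-T}^{t_1}Y\to0$. We claim that
\begin{equation}\label{claim}
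\liminf_{t\to-\infty}\int mw^2=0 .
\end{equation}
Granting this, we get $|\tilde u-u|^2(x_0,t_0)\le B^2/4$ at every point, whence $B=0$.

To prove \eqref{claim}, let $\tilde m=me^{\beta(\kappa)w}$. This is the weight of $\tilde u$ with base phase $\theta_0=\psi(x_0,t_0)$. It satisfies Lemma \ref{ident} and \eqref{anc}, with its own function $\tilde Q$. Since $mw^2\lesssim|\tilde m-m|$, it is enough to estimate $n:=\tilde m-m$ in $L^1$.

Fix $t'$, and put $s'=t_0-t'$. Let $F(\cdot,t')$ be smooth with bounded derivatives, with $|F|\le1$ and $|F_x|\le s'^{-1/3}$. In the variables $v$ and $\tau=1/s$,
\[
F_t-vF_x+d(\kappa)F_{xx}=\tau^2\big(F_\tau+d(\mathsf K(v))F_{vv}\big).
\]
Extend $F$ to $0\le\tau\le1/s'$ by solving the uniformly parabolic equation $F_\tau+d(\mathsf K(v))F_{vv}=0$ backward from $\tau=1/s'$. The maximum principle, applied to $F$ and $F_v$, gives $|F|\le1$ and $|F_x|\le s'^{2/3}/s$.

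As $t\to-\infty$ we have $\int nF\to0$, because $F$ is continuous up to $\tau=0$ and the two limits in \eqref{lim} agree. Hence, by \eqref{fw}, \eqref{anc} and H\"older's inequality,
\[
\Big|\int nF\Big|(t')\lesssim\int_{s'}^\infty\Big((Q+\tilde Q)^{3/4}+\frac{s'^{2/3}}s(Q+\tilde Q)^{1/2}+s^{-10}\Big)ds\lesssim s'^{-1/12}.
\]
Take for $F(\cdot,t')$ a mollification of the sign of $n$ at a scale comparable to $s'^{1/3}$. We obtain
\[
\|n(t')\|_{L^1}\lesssim s'^{-1/12}+s'^{1/3}\|n_x(t')\|_{L^1}\lesssim s'^{-1/12}+s'^{1/3}(Q+\tilde Q)^{1/4}(t').
\]
By \eqref{anc}, $Q+\tilde Q\le s'^{-3/2}$ along some sequence $t'\to-\infty$. Along it, $\|n(t')\|_{L^1}\lesssim s'^{-1/24}$. This proves \eqref{claim}.
\end{proof}

The next lemma provides both existence and convergence to sinks. Fix distinct wave numbers $k_1,\dots,k_l$ within $O(\eps)$ of $1$, and let
\[
\Xi_j(x,t)=\max_i\,(k_ix+\omega(k_i)t+\theta_i^j),
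\]
where $\theta_i^j\to\theta_i\in[-\infty,\infty)$ as $j\to\infty$, and not all $\theta_i$ equal $-\infty$.

\begin{lemma}\label{conv}
Let $u_j$ be $\eps$-solutions on $[-S_j-T-1,\infty)$, with $S_j\to\infty$ and lifted phases $\psi_j$. Assume that, for $t\in[-S_j-T,-S_j]$, the quantity
\[
|\psi_j-\Xi_j|+|\pa_x(\psi_j-\Xi_j)|+E_2
\]
is bounded and tends to zero as the distance from $x$ to the corners of $\Xi_j(\cdot,t)$ tends to infinity, all uniformly in $j$ and $t$. Then $(u_j,\psi_j)$ converges locally uniformly to an entire $\eps$-solution with
\[
\mu[\psi]=\mu:=\sum_ie^{\beta(k_i)\theta_i}\delta_{k_i}.
\]
\end{lemma}

\begin{proof}
Take the origin as base point. First take $\theta_0=0$, and consider times $t\in[-S_j-T,-S_j]$. The weight of the phase $\Xi_j$ is the maximum of the weights of its $l$ affine pieces. By Laplace's method, the $i$th of these has mass $e^{\beta(k_i)\theta_i}+o(1)$, concentrates at $\kappa=k_i$, and is bounded by $CS_j^{-1/2}$. The last bound shows that neighborhoods of fixed size of the corners carry vanishing mass. The hypothesis therefore implies, for the weights of $u_j$,
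\[
\mu_{-S_j}\to\mu,\qquad\int m(p^2+E_2^2)\to0\quad\text{uniformly for these times}.
\]

By \eqref{m1}, the mass for $\theta_0=\psi_j(0,0)$ is close to one. So $\psi_j(0,0)$ is bounded, and parabolic regularity gives locally convergent subsequences. It also follows that $Z_j\to0$, where $Z_j$ is the quantity in \eqref{m2} for $t_1=-S_j$. Choose $A_j\to\infty$ with $A_j^{1/2}Z_j\le1$. In \eqref{rate} take $t'=-S_j$, let $j\to\infty$, and then let $t\to-\infty$. We find that every limit satisfies $\mu[\psi]=\mu$. By Lemma \ref{uniq}, the whole sequence converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\mu=\sum_ie^{\beta(k_i)\theta_i}\delta_{k_i}\in\fM_\eps$, and take $\theta_i^j=\theta_i$ and $S_j=j$. At time $-j-T-1$, let $\Psi$ be the mollification of $\Xi_j$ by $\chi_0$, and prescribe $u_j=U(\Psi;\Psi_x)$. These data satisfy $[u_j]\lesssim\eps$, so Proposition \ref{stab} bounds the solutions for all later times. The data are exact wave trains at distance $O(1)$ or more from the corners. On the next $T+1$ units of time, the deviation from these wave trains therefore decays exponentially with the distance to the corners. Lemma \ref{conv} yields an entire $C\eps$-solution with measure $\mu$.

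A general $\mu\in\fM_\eps$ is a limit of finitely supported $\mu_j\in\fM_\eps$. The corresponding phases satisfy $\psi_j(0,0)=\Psi_{\mu_j}(0,0)+O(1)$, so a subsequence of the solutions converges. By Lemma \ref{meas}, the limit has measure $\mu$. It is unique by Lemma \ref{uniq}, and we call it $u_\mu$. The same compactness argument shows that $\mu\mapsto u_\mu$ is continuous.

Assertions (i) and (ii) follow from Lemmas \ref{meas} and \ref{uniq}. By \eqref{lim}, translating $\psi$ replaces $\mu$ by $\sT_{x,t,0}\mu$, and adding an integer $j$ to $\psi$ replaces $\mu$ by $e^{j\beta}\mu$. This gives (iv) and the first part of (iii). Every $\Z$-orbit meets the compact set $\{\mu:0\le\Psi_\mu(0,0)\le1\}$. So the quotient is compact, and the induced continuous injection is a homeomorphism onto its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attr}]
The global bound is Proposition \ref{stab}. For any $x_j$ and any $t_j\to\infty$, a subsequence of $u(x_j+\cdot,t_j+\cdot)$ converges locally to an entire $C\eps$-solution. By Theorem \ref{main}(ii), the limit is some $u_\mu$. This proves the first convergence statement.

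Under the additional hypothesis, $u(x,t)-U(k_\pm x+\omega(k_\pm)t+\theta_\pm;k_\pm)$ tends to zero with its derivatives as $x\to\pm\infty$, uniformly for $t\in[1,T+1]$. Adjust $\theta_\pm$ by integers so that $\psi-\Xi\to0$ at both ends, where $\Xi=\max_\pm(k_\pm x+\omega(k_\pm)t+\theta_\pm)$. Put $\mu=\sum_\pm e^{\beta(k_\pm)\theta_\pm}\delta_{k_\pm}$.

Given $x_j$ and $t_j\to\infty$, let $n_j$ be the integer part of $\Xi(x_j,t_j)$. Along a subsequence, $\sT_{x_j,t_j,n_j}\mu$ converges to a nonzero measure $\mu'$. By Lemma \ref{conv}, the translates of $u$ by $(x_j,t_j)$ converge to $u_{\mu'}$. So do those of $u_\mu$, by Theorem \ref{main}. Hence $(u-u_\mu)(x_j,t_j)\to0$, which is the asserted uniform convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{defects}]
Laplace's method computes the measure of a wave train, and (i) follows from Lemma \ref{uniq}.

By Theorem \ref{main}(iii)--(iv), $u_\mu$ is invariant under translation by $(x,t)$ exactly when $kx+\omega(k)t$ equals one and the same integer throughout the support of $\mu$. For $(x,t)\ne0$, strict convexity of $\omega$ allows at most two such $k$. This is (iii). It also gives the periodicity in (ii), because the two affine phases agree along lines of the stated speed.

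For the limits, use the uniform continuity of $\mu\mapsto u_\mu$ on compact sets, and consider $\sT_{x,t,\theta}\mu$ with $\theta$ the integer part of $\Psi_\mu(x,t)$. The mass of this measure is bounded above and below. In case (ii) it concentrates at $k_\pm$ as $x\to\pm\infty$. In case (iv), the function $k\mapsto kx+\omega(k)t$ has second derivative $t\omega''$. As $t\to-\infty$, the mass therefore concentrates on two consecutive atoms, and as $t\to+\infty$, on the two extreme ones. Both limits are uniform in $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
Lemma \ref{scalar} below gives a homeomorphism $\Psi\mapsto\mu[\Psi]$ of $\mathcal W_\eps$ onto $\fM_\eps$. It transforms translations and integer shifts as in Theorem \ref{main}. Set $u^\Psi=u_{\mu[\Psi]}$. The estimate follows by comparing both solutions with $\Psi_{\mu[\Psi]}$.
\end{proof}

\appendix
\section{Entire solutions of the scalar equation}

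\begin{lemma}\label{scalar}
For small $\eps$, the limit \eqref{lim}, with $\Psi$ in place of $\psi$, defines a homeomorphism of $\mathcal W_\eps$ onto $\fM_\eps$. Moreover $|\Psi-\Psi_{\mu[\Psi]}|\lesssim\eps^{1/4}$.
\end{lemma}

\begin{proof}
The slope $\Psi_x$ solves a scalar uniformly parabolic conservation law. Hence the bound $|\Psi_x-1|\le\eps$ is preserved, and higher derivatives are $O(\eps)$ after one unit of time. This replaces \eqref{tube} and Proposition \ref{stab}. Put
\[
\psi=\Psi,\qquad R_1=R_2=0,\qquad E_2=|\Psi_{xx}|,\qquad E_1=|w_x|,\qquad B=\sup|w|,
\]
and read $w$ for $\tilde u-u$. Then \eqref{pe}, \eqref{s1} and \eqref{s2} hold trivially, as do the instances of \eqref{tay} that we used.

The difference $w$ solves a linear equation whose coefficients, with their derivatives, are within $O(\eps)$ of those of $w_t=\omega'(1)w_x+d(1)w_{xx}$. Duhamel's formula on an interval of length $T$ gives
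\[
|w_x|+|w_t|\lesssim(T^{-1/2}+C_T\eps)B,
\]
which implies \eqref{s0}. No other property of \eqref{rd} entered the proofs of Propositions \ref{mass} and \ref{comp} or of Lemmas \ref{meas}--\ref{conv}. They therefore hold for \eqref{wh}.

The construction in the proof of Theorem \ref{main}, with the mollified $\Xi_j$ as data, realizes each $\mu\in\fM_\eps$ by a unique element of $\mathcal W_\eps$, which depends continuously on $\mu$. Conversely, let $\Psi\in\mathcal W_\eps$ and $\mu=\mu[\Psi]$. Then $\Psi-\Psi_\mu$ is bounded, and $\Psi_\mu(x,0)/x$ tends to the two ends of the support of $\mu$ as $x\to\pm\infty$. So $\mu\in\fM_\eps$.
\end{proof}

\end{document}
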